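\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\la}{\lambda}
\newcommand{\W}{\mathcal{W}}

\begin{document}
\title[Inverse scattering on surfaces]{Fixed energy inverse scattering on surfaces with Euclidean ends and arbitrary topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an orientable surface with Euclidean ends, of any genus and with any number of ends, we prove that the scattering matrix of $\Delta+V$ at one frequency $\la>0$ determines a bounded potential $V$ which decays exponentially at some rate. More generally, it suffices that $V=O(e^{-\omega(r)})$ for a regular weight $\omega$ with $\int_1^\infty\omega(r)r^{-2}dr=\infty$. The surface need not be known: it is recovered together with $V$, up to the conformal gauge of the equation. If the integral converges, uniqueness fails for complex potentials in $\rr^2$.
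\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with recovering a Schr\"odinger operator $\Delta+V$ on a surface from its scattering matrix $S_V(\la)$ at a single frequency $\la>0$. Strong decay of $V$ is needed, since Grinevich--Novikov \cite{GN} found real Schwartz potentials in $\rr^2$ which do not scatter at a given frequency. In $\rr^n$ with $n\geq3$, exponential decay is enough, by Novikov \cite{No2}; see also \cite{ER,UV}. In $\rr^2$, exponentially decaying potentials are treated in \cite{No1,GN} under a smallness assumption. For compactly supported potentials the question reduces to an inverse boundary problem. That problem was solved by Bukhgeim \cite{Bu} in the plane (see \cite{CW,Fe} for $L^p$ potentials), by Guillarmou--Tzou \cite{GT} on a given surface, and by C\^arstea--Liimatainen--Tzou \cite{CLT} for smooth potentials on an unknown surface.

The work closest to ours is that of Guillarmou--Salo--Tzou \cite{GST}; a magnetic version is in \cite{PT}. On a given surface of genus $\mathsf g$ with $N$ Euclidean ends, they identify a real potential $V\in C^{1,\alpha}$ in two cases:
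\[
N\geq\max(2\mathsf g+1,2)\ \text{ and }\ V=O(e^{-\gamma r}),\qquad\text{or}\qquad N\geq \mathsf g+1\ \text{ and }\ V=O(e^{-\gamma r^2}).
\]
Here $r$ is the distance to a fixed point, and the bounds are required for \emph{every} $\gamma>0$. Both the topological condition and the decay condition come from the use of stationary phase. One needs holomorphic phases of slow growth with prescribed critical points, and $V$ has to compensate for the exponential of every multiple of the phase.

We shall remove the topological condition and lower the decay to the threshold of quasianalyticity. Call \emph{weight} a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$ such that $\omega(r)/r$ is nonincreasing and $\omega(e^s)$ is convex in $s$. Our condition is that of Ingham \cite{In}:
\begin{equation}\label{ingham}
\int_1^\infty\frac{\omega(r)}{r^2}\,dr=\infty .
\end{equation}
It holds for $\gamma r$ with any $\gamma>0$, and for weights equal to $r/\log r$ or $r/(\log r\log\log r)$ at infinity. Potentials may be complex. In that case we assume them to be nonresonant at $\la$ (see Section \ref{setting}), so that $S_V(\la)$ is defined. Real potentials are always nonresonant.

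\begin{theorem}\label{main}
Let $(M_j,g_j)$, $j=1,2$, be connected orientable smooth surfaces with $N\geq1$ Euclidean ends, and let $\omega$ be a weight satisfying \eqref{ingham}. Let $V_j\in e^{-\omega(r)}L^\infty(M_j)$, and suppose that $S_{V_1}(\la)=S_{V_2}(\la)$ for one $\la>0$. Then there are a diffeomorphism $\Psi:M_1\to M_2$, equal to the identity near infinity in the coordinates of the ends, and a real function $\beta\in C_c^\infty(M_1)$, such that
\[
\Psi^*g_2=e^{2\beta}g_1,\qquad V_1-\la^2=e^{2\beta}(V_2\circ\Psi-\la^2).
\]
\end{theorem}

Conversely, such a transformation preserves $S_V(\la)$. A conformal self-map which is the identity on an open set is the identity, so we obtain the

\begin{coro}\label{fixed}
On any connected orientable surface with Euclidean ends, $S_V(\la)$ at one $\la>0$ determines $V$ in the class $e^{-\omega(r)}L^\infty$, for every weight satisfying \eqref{ingham}. In particular it determines $V$ among the bounded real potentials which are $O(e^{-\gamma r})$ for some $\gamma>0$.
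\end{coro}

This contains both cases of \cite[Theorem 1.1]{GST}. It also covers, for instance, surfaces of positive genus with one end, to which that theorem does not apply at any rate of decay. The condition on $\omega$ in Theorem \ref{main} and Corollary \ref{fixed} cannot be relaxed.

\begin{prop}\label{sharp}
If a weight $\omega$ does not satisfy \eqref{ingham}, then for each $\la>0$ there is a nonzero nonresonant potential $V\in e^{-\omega(r)}L^\infty(\rr^2)$ with $S_V(\la)=S_0(\la)$.
\end{prop}

This example is complex valued. It combines Ingham's theorem with the known invisibility of potentials with one-sided Fourier support \cite{LM}. We do not claim that \eqref{ingham} is necessary on every individual surface, or for real potentials.

The proof uses only the harmonic functions $\eta\cdot X$, $\eta\in\rr^2$, where $X$ is a harmonic map asymptotic to the Euclidean coordinate in each end. Such a map exists in any topology. Equality of the scattering matrices makes the Wronskian at infinity of solutions of the two equations vanish when $\eta=0$. We continue this relation quasianalytically to solutions of growth $e^{\pm\eta\cdot X}$, in the spirit of the analytic continuation in \cite{No2,ER,UV}. Exceptional values of $\eta$ are avoided by allowing polynomial amplitudes. The relation makes a certain $1$-form in $\eta$ exact, and its primitive tends, as $\eta\to\infty$, to a kernel which solves the first equation in one variable and the second equation in the other. Mixed Green kernels of this kind, constructed by other means, appear in recent work on the anisotropic Calder\'on problem \cite{CJLT}; see also \cite{OA}. Our kernel has a singularity of finite order, so it defines a local operator between solutions. The leading coefficients of this operator are holomorphic or antiholomorphic, and their decay forces it to be the identity.

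Section \ref{sec2} introduces the harmonic weights and a quasianalytic class. Section \ref{sec3} proves Carleman estimates, with no condition on the critical points of the weight. In Section \ref{sec4} we build families of exponentially growing solutions, and in Section \ref{sec5} we prove that their Wronskians vanish. Theorem \ref{main} is proved in Section \ref{sec6}. The appendix contains a local expansion lemma and the proof of Proposition \ref{sharp}.

\section{Harmonic functions on a surface with Euclidean ends}\label{sec2}

\subsection{The surface and the resolvent}\label{setting}
Outside a compact set, $(M,g)$ is a disjoint union of ends $E_1,\dots,E_N$, each with a fixed isometric coordinate $z:E_i\to\{|z|>r_0\}\subset\cc=\rr^2$, where $r_0\geq2$. Let $\rho\geq1$ be a smooth function equal to $|z|$ in the ends and at most $r_0$ elsewhere. The Laplacian is nonnegative, $\|\cdot\|$ is the $L^2$ norm, and $\cjg u,v\cjd=\int uv$ is \emph{bilinear}. A subscript $c$ indicates compact support. A function $f$ is \emph{rapidly decreasing} if $\rho^nf\in L^2$ for all $n$.

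Until the appendix, $\omega$ satisfies \eqref{ingham}. By convexity $\omega(r)/\log r\to\infty$. Since $\omega$ is subadditive, the hypothesis on $V$ reads $|V|\leq Ce^{-\omega(\rho)}$. We set
\[
P=\Delta_g+V-\la^2 .
\]
First derivatives will be estimated, often without comment, by Caccioppoli's inequality: if $U'$ is the unit neighbourhood of $U$, $\tau\geq1$ and $|d\phi|\leq\tau$ on $U'$, then
\begin{equation}\label{cacc}
\|e^\phi du\|_{L^2(U)}\leq C\tau\|e^\phi u\|_{L^2(U')}+C\|e^\phi Pu\|_{L^2(U')}.
\end{equation}

We recall some direct scattering theory; see \cite{Me} and \cite[Section 5]{GST}. The limiting resolvent $R_0=(\Delta_g-(\la-i0)^2)^{-1}$ is bounded from $\rho^{-2}L^2$ to $\rho L^2$. We say that $V$ is \emph{nonresonant} if $1+VR_0$ is invertible on $\rho^{-2}L^2$. For real $V$ this is the limiting absorption principle. The operator
\[
R_V=R_0(1+VR_0)^{-1}:\rho^{-2}L^2\to\rho L^2
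\]
is then a right inverse of $P$, and $R_VP\phi=\phi$ for $\phi\in H^2_c$. For each smooth function $f$ on the $N$ circles at infinity, there is a unique \emph{scattering solution} of $Pu=0$ with
\[
u-\rho^{-1/2}\big(e^{i\la\rho}f+e^{-i\la\rho}f_-\big)\in L^2
\]
for some smooth $f_-$. By definition $S_V(\la)f=f_-$.

\subsection{Harmonic weights}
Adding one point to each end gives a closed Riemann surface $\widehat M$. On it, Poisson's equation can be solved for every smooth source of integral zero. Let $\chi$ be supported in the ends and equal to $1$ near infinity. The function $\Delta_g(\chi z)$ has compact support and integral zero. Hence there is a harmonic map $X:M\to\rr^2$ with
\begin{equation}\label{X}
X=z+a_i+O(\rho^{-1}),\qquad dX=dz+O(\rho^{-2})\qquad\text{in }E_i,
\end{equation}
for some constants $a_i$. In the same way, whenever $K>0$ and $2\pi\sum_i\mu_i=K\int_M\rho^{-3}$, we can correct $\chi(\mu_i\log\rho+K/\rho)$ by a smooth function on $\widehat M$ to obtain $\psi_0$ with
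\begin{equation}\label{psi0}
-\Delta_g\psi_0=K\rho^{-3},\qquad d\psi_0\in L^\infty,\qquad \psi_0=\mu_i\log\rho+O(1)\ \text{ in }E_i .
\end{equation}
For $\eta\in\rr^2$ we put
\[
\|u\|_{m,\eta}=\|\rho^me^{-\eta\cdot X}u\|,\qquad
\mc H(\eta)=\{u:\ Pu=0,\ \|u\|_{-m,\eta}<\infty\text{ for some }m\}.
\]
We always write $\eta=t\theta$, with $t\geq0$ and $\theta=e^{i\vartheta}$, and $\kappa=\kappa(t)=(t^2+\la^2)^{1/2}$.

\subsection{A quasianalytic class}
Set $\Lambda_n=\sup_{r>0}r^ne^{-\omega(r)/4}$. For $n\geq1$ we have $\Lambda_n=(n\ell_n)^n$, where $\ell_n=\sup_{s>0}se^{-\omega(ns)/(4n)}$ is nondecreasing in $n$. A smooth function on an interval, with values in a Banach space, is \emph{of class $\mc Q$} if $\|f^{(n)}\|\leq C^{n+1}\Lambda_n$ for all $n$, locally uniformly.

\begin{lemma}\label{Q}
The class $\mc Q$ contains the analytic functions. It is stable under bounded bilinear maps and under inversion of invertible operators. A function of class $\mc Q$ which vanishes to infinite order at one point of the interval is zero.
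\end{lemma}
\begin{proof}
The first claim follows from $\ell_n\geq\ell_1$. If $f$ is of class $\mc Q$, then $\|f^{(j)}\|\leq C(C\ell_n)^jj!$ for $j\leq n$. Up to order $n$, these are the bounds of an analytic function with radius of convergence $(C\ell_n)^{-1}$. The usual majorant series therefore bound the $n$th derivative of a product or an inverse by $C'(C'\ell_n)^nn!$.

The sequence $\Lambda_n$ is logarithmically convex. Given $r\geq1$, let $n$ be the integer part of the slope of a supporting line of $s\mapsto\omega(e^s)/4$ at $s=\log r$. Then $r^n/\Lambda_n\geq cr^{-1}e^{\omega(r)/4}$. Thus $\int_1^\infty r^{-2}\log\sup_n(r^n/\Lambda_n)\,dr=\infty$, which is the Denjoy--Carleman criterion for the last claim \cite[Theorem 19.11]{Ru}.
\end{proof}

\section{Carleman estimates for harmonic weights}\label{sec3}

\subsection{Compact sets}
Let $\mc K$ be the Gauss curvature. For real smooth $\phi$ and $w\in H^2_c$,
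\begin{align}
\|e^\phi\Delta_gw\|^2&\geq2\int(\mc K-\Delta_g\phi)e^{2\phi}|dw|^2,\label{boch}\\
\|e^\phi dw\|^2&=\|d(e^\phi w)\|^2+\int(|d\phi|^2-\Delta_g\phi)e^{2\phi}|w|^2.\label{hardy}
\end{align}
The first line is the Bochner--Kodaira inequality for the sections $\pl w$ and $\pl\bar w$ of the canonical bundle, whose metric is multiplied by $e^{2\phi}$. In a chart with $g=e^{2\beta}|dz|^2$, its curvature term is $[L^*,L]=2\pl_z\pl_{\bar z}(\phi-\beta)$, where $L=\pl_{\bar z}-\pl_{\bar z}(\phi-\beta)$. The second line is an integration by parts.

\begin{lemma}\label{compact}
Let $\Omega\Subset M$ be open. There is $C$ such that, for every real harmonic function $\varphi$ on $\Omega$ and every $w\in H^2_c(\Omega)$,
\[
\|e^\varphi w\|_{H^1}+\big\||d\varphi|e^\varphi w\big\|\leq C\|e^\varphi Pw\| .
\]
\end{lemma}
\begin{proof}
Take $\phi=\varphi+\psi_0$ with $K$ large. Then \eqref{boch} and \eqref{hardy} give
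\[
\|e^\phi\Delta_gw\|^2\geq cK\|e^\phi dw\|^2\geq c^2K^2\|e^\phi w\|^2 ,
\]
with $c=c(\Omega)>0$. Fix $K$ so that $V-\la^2$ is absorbed, remove the bounded function $\psi_0$ from the weight, and apply \eqref{hardy} with $\phi=\varphi$.
\end{proof}

\subsection{The ends}
In this subsection $z=x_1+ix_2$, $r=|z|$ and $r_t=(x_1^2+t^2x_2^2/\kappa^2)^{1/2}$. For $t\geq t_0>0$, the functions $r$ and $r_t$ are uniformly comparable. The weights in (ii) below are adapted from Froese--Herbst \cite{FH}.

\begin{lemma}\label{flat}
Let $q\in r^{-2}L^\infty(\{r>1\})$ and $t_0>0$.

\noindent(i) For each $m\in\rr$ there is $C$ such that, for large $t$ and $w\in H_c^2(\{r>1\})$,
\[
t\|r^{m-2}e^{-tx_1}w\|\leq C\|r^me^{-tx_1}(\Delta+q-\la^2)w\|.
\]
(ii) There are $\eps,C,r_1>0$ such that, for all $t\geq t_0$, $m\geq1$ and $w\in H_c^2(\{r>r_1\})$,
\[
\|r^{-2}e^{\psi_m-tx_1}w\|\leq C\|e^{\psi_m-tx_1}(\Delta+q-\la^2)w\|,\qquad \psi_m=m\log(1+\eps r_t/m).
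\]
\end{lemma}
\begin{proof}
Let $\psi$ be a function of $r_t$ such that $|\pl^\alpha\psi|\leq C_0sr^{1-|\alpha|}$ for $1\leq|\alpha|\leq4$. Here $s$ is a smooth function with $0<s\leq1$ and $|ds|\leq C_0s/r$. Put $\phi=\psi-tx_1$ and $v=e^\phi w$. We claim that
\begin{equation}\label{comm}
\|e^\phi(\Delta-\la^2)w\|^2\geq\int\Big(4t^2\big(\psi''+\frac{\psi'}{r_t}\big)-C\big(\frac{ts^2}{r}+\frac{s}{r^3}\big)\Big)|v|^2
\end{equation}
if $t\geq t_0$ and $r\geq\max(1,C/t)$ on the support of $w$. Primes denote derivatives in $r_t$, and $C$ depends only on $C_0,t_0,\la$.

The conjugated operator is $A_1+A_2$, with $A_1=\Delta-|d\phi|^2-\la^2$ and $A_2=2\nabla\phi\cdot\nabla-\Delta\phi$. Integration by parts gives
\[
\|(A_1+A_2)v\|^2=\|A_1v\|^2+\|A_2v\|^2+\int 4D^2\psi(\nabla v,\nabla\bar v)+\big(4D^2\psi(\nabla\phi,\nabla\phi)-\Delta^2\psi\big)|v|^2 .
\]
Let $U=|\nabla v|+t|v|$. The definition of $A_2$ gives $t|\pl_1v|\leq|A_2v|+CsU$. Hence
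\[
4D^2\psi(\nabla v,\nabla\bar v)\geq4\pl_2^2\psi\,|\nabla v|^2-C\frac sr|\pl_1v|U\geq 4\pl_2^2\psi\,|\nabla v|^2-|A_2v|^2-C\frac{s^2}{rt}U^2 .
\]
Pairing $A_1v$ with $\bar v\,\pl_2^2\psi$ and with $\bar vs^2/r$, we find
\begin{gather*}
\int\pl_2^2\psi\,|\nabla v|^2\geq\int\Big(\kappa^2\pl_2^2\psi-C\big(\frac{ts^2}r+\frac s{r^3}\big)\Big)|v|^2-\frac18\|A_1v\|^2,\\
\int\frac{s^2}{rt}U^2\leq C\int\frac{ts^2}{r}|v|^2+C\int\frac{s^2}{rt^3}|A_1v|^2 .
\end{gather*}
The terms in $A_1v$ are absorbed when $rt$ is large. Finally,
\[
D^2\psi(\nabla\phi,\nabla\phi)=t^2\pl_1^2\psi+O(ts^2/r),\qquad t^2\pl_1^2\psi+\kappa^2\pl_2^2\psi=t^2(\psi''+\psi'/r_t).
\]
This proves \eqref{comm}.

For (i), take $\psi=m\log r_t+r_t^{-1/2}$ and $s=1/r$. The main term in \eqref{comm} is $t^2r_t^{-5/2}$. For large $t$ it dominates both the error $O(tr^{-3})$ and $|q|^2$.

For (ii), take $\psi=\psi_m$ and $s=\psi'=\eps/(1+\eps r_t/m)$. Then $C_0$ is independent of $m$ and $\eps\leq1$, and the main term is $4t^2s^2/(\eps r_t)$. It dominates $Cts^2/r$ once $\eps$ is fixed small enough. Since $s\geq\eps/(1+r)$, it is also at least $ct^2s/r^2\geq c'r^{-3}$. So it dominates $Cs/r^3$ and $|q|^2$ for large $r$.
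\end{proof}

\subsection{The whole surface}
Let $\varrho=\varrho_{m,n}$ be a positive smooth function equal to $\rho^m$ in $E_1$ and to $\rho^{-n}$ in the other ends.

\begin{prop}\label{global}
Let $n\geq0$. For every sufficiently large $m$ there are $C,t_1$ such that
\[
\|\rho^{-2}\varrho\, e^{-\eta\cdot X}w\|\leq C\|\varrho\, e^{-\eta\cdot X}Pw\|,\qquad w\in H_c^2(M),\quad|\eta|\geq t_1 .
\]
\end{prop}
\begin{proof}
In each end, $\theta\cdot X$ is the real part of a holomorphic function $\zeta=\bar\theta z+O(1)$ of $z$. Fix $r_1$, independent of $\theta$, such that $\zeta$ is a coordinate with $|\zeta|>1$ and $|\zeta'|\geq1/2$ for $\rho\geq r_1$. There $P=|\zeta'|^2(\Delta_\zeta-\la^2+O(\rho^{-2}))$. Write $v=e^{-\eta\cdot X}w$. For large $t$, Lemma \ref{flat}(i) gives
\begin{equation}\label{outer}
t\|\rho^{-2}\varrho v\|\leq C\|\varrho e^{-\eta\cdot X}Pw\|\qquad\text{if }\operatorname{supp}w\subset\{\rho>r_1\}.
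\end{equation}

Next take $\psi_0$ in \eqref{psi0} with $\mu_i=-n-3$ for $i\geq2$. Set $\phi=\psi_0-\eta\cdot X$ and $\til\phi=\phi-\frac32\log\rho$. For large $K$, \eqref{boch} and \eqref{hardy} yield
\[
\|e^\phi\Delta_gw\|^2\geq K\|e^{\til\phi}dw\|^2\geq K\int\Big(|d\til\phi|^2+\frac K2\rho^{-3}\Big)\rho^{-3}e^{2\phi}|w|^2 .
\]
Fix $K$ so that this absorbs $V-\la^2$ on $\{\rho\leq r_1\}$. On $\{r_1\leq\rho\leq\sqrt t+1\}$ we have $|d\til\phi|^2\rho^{-3}\geq ct^2\rho^{-3}\geq c'\sqrt t$, so $V-\la^2$ is absorbed there too for large $t$. Thus
\begin{equation}\label{inner}
\|v\|_{L^2(\rho\leq r_1)}+t\|v\|_{L^2(r_1\leq\rho\leq r_1+3)}\leq C\|e^\phi Pw\|\qquad\text{if }\operatorname{supp}w\subset\{\rho\leq\sqrt t+1\}.
\end{equation}

Let $m\geq\mu_1+3$, so that $e^{\psi_0}\leq C\rho^{-3}\varrho$. For general $w$, denote by $I_1$ the left side of \eqref{inner}, and put $I_2=\|\rho^{-2}\varrho v\|_{L^2(\rho\geq r_1+2)}$ and $J=\|\varrho e^{-\eta\cdot X}Pw\|$. Apply \eqref{outer} with a cutoff varying on $\{r_1+1\leq\rho\leq r_1+2\}$, and \eqref{inner} with a cutoff varying on $\{\sqrt t\leq\rho\leq\sqrt t+1\}$. By \eqref{cacc},
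\[
tI_2\leq CJ+CI_1,\qquad I_1\leq CJ+C\sqrt t\,I_2 .
\]
For large $t$ this gives $I_1+I_2\leq CJ$.
\end{proof}

\begin{prop}\label{solve}
For every $\eta\in\rr^2$ there are $m,C$ and a linear right inverse $R$ of $P$ such that $\|Rf\|_{-m,\eta}\leq C\|f\|_{2,\eta}$. For large $|\eta|$, one can choose $m$ and $C$ independent of $\eta$.
\end{prop}
\begin{proof}
For $\eta=0$ take $R_V$. For $\eta\neq0$, by duality and a change of sign of $\eta$, it suffices to find $m$ with
\begin{equation}\label{apriori}
\|w\|_{-2,\eta}\leq C\|Pw\|_{m,\eta},\qquad w\in H^2_c(M).
\end{equation}
For large $|\eta|$ this holds uniformly, by Proposition \ref{global} with $n=0$.

Fix $\eta\neq0$. Use the coordinates $x_1+ix_2=\bar\theta z$ in each end, and extend the functions $\psi_m$ to $M$ by a fixed cutoff. Lemma \ref{flat}(ii) gives a compact set $M'$ and a constant $C$, both independent of $m$, with
\begin{equation}\label{fred}
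\|e^{\psi_m}w\|_{-2,\eta}\leq C\|e^{\psi_m}Pw\|_{0,\eta}+C\|w\|_{L^2(M')}.
\end{equation}
Suppose that \eqref{apriori} fails for every $m$. Choose $w_m$ with $\|w_m\|_{-2,\eta}=1$ and $\|e^{\psi_m}Pw_m\|_{0,\eta}\leq1/m$. By \eqref{fred} and local compactness, a subsequence converges to a solution $w\neq0$ of $Pw=0$ such that $e^{-t\theta\cdot X}w$ is rapidly decreasing.

By a cutoff argument, \eqref{fred} applies to any solution with this decay. Letting $m\to\infty$, we get $e^{2c\rho}e^{-t\theta\cdot X}w\in L^2$, where $c>0$ depends only on a lower bound for $t$. So the rapid decrease persists with $t+c$ in place of $t$, and then with $t+jc$ for all $j\in\mathbb N$. For large $j$, Proposition \ref{global} and another cutoff give $w=0$, a contradiction.
\end{proof}

\section{Families of complex geometric optics solutions}\label{sec4}

Our parameter is $\sigma=(t,\theta)\in\Sigma=[0,\infty)\times S^1$. Thus the direction is retained at $\eta=0$. We denote by $\pl_\sigma$ either $\pl_t$ or $\pl_\vartheta$, and we set $x_1+ix_2=\bar\theta z$.

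\subsection{The free equation}
Faddeev's fundamental solution \cite{Fa} of $\Delta-\la^2$ in $\rr^2$ is
\[
G_\sigma(z)=\frac1{2\pi}\int_t^\infty e^{-\mu|x_1|}\frac{\cos(\kappa(\mu)x_2)}{\kappa(\mu)}\,d\mu
-\frac{1_{x_1>0}}{2\pi}\int_{-\kappa(t)}^{\kappa(t)}e^{i\xi x_2}\frac{\sinh(x_1\sqrt{\xi^2-\la^2})}{\sqrt{\xi^2-\la^2}}\,d\xi ,
\]
as one checks by Fourier transformation in $x_2$. It satisfies
\begin{equation}\label{dG}
\pl_tG_\sigma=-\frac{e^{tx_1}\cos\kappa x_2}{2\pi\kappa},\qquad \pl_\vartheta G_\sigma=-\frac{e^{tx_1}\sin\kappa x_2}{2\pi}.
\end{equation}
The first formula is immediate. For $x_1<0$, applying $\pl_\vartheta=x_2\pl_1-x_1\pl_2$ to the first integrand gives $\pl_\mu(e^{\mu x_1}\sin(\kappa(\mu)x_2))$, which proves the second formula there. Both sides solve the homogeneous equation in $\rr^2$, so they agree everywhere.

Put $k_\sigma=e^{-\eta\cdot z}G_\sigma$. The second integral is $O(\kappa|z|e^{tx_1})$, and the part $\mu\leq t+1$ of the first is $O(e^{-t|x_1|})$. The remaining part is $O(e^{-t|x_1|}/|x_1|)$ by direct estimation. It is also $O(e^{-t|x_1|}/|x_2|)$, by the second mean value theorem in the variable $\kappa(\mu)$. Together with \eqref{dG}, this gives
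\begin{equation}\label{kpoly}
|\pl_\sigma^\alpha k_\sigma(z)|\leq C_\alpha(1+t)^{1+|\alpha|}\big(|z|^{-1}+|z|^{1+|\alpha|}\big).
\end{equation}
Cauchy's inequality on a disc of radius $cn/(n+|z|)$ bounds the $n$th $t$-derivatives of $e^{\pm i\kappa x_2}$ and $e^{\pm i\kappa x_2}/\kappa$ by $C^{n+1}(n+|z|)^n$. Since $\pl_tk_\sigma=-x_1k_\sigma-\cos(\kappa x_2)/(2\pi\kappa)$, we obtain, locally uniformly in $t$,
\[
|\pl_t^nk_\sigma(z)|\leq C^{n+1}(n+|z|)^n(|z|^{-1}+|z|).
\]
Now $(n+|z-z'|)^n\leq C^n\Lambda_ne^{\omega(|z|)/4+\omega(|z'|)/4}$. By Schur's test,
\begin{equation}\label{kQ}
t\mapsto k_\sigma*\ \text{ is of class $\mc Q$ as a map from }e^{-\omega/2}L^2\text{ to }e^{\omega/2}L^2 .
\end{equation}
Here $\omega$ stands for $\omega(|z|)$ on $\rr^2$ and for $\omega(\rho)$ on $M$. Let $e_\sigma^\pm=e^{tx_1\pm i\kappa x_2}$. The functions $\pl_t^je_\sigma^\pm$ solve the free equation. By the same bounds, each $e^{-\eta\cdot z}\pl_t^je^\pm_\sigma$ is of class $\mc Q$ in $t$, with values in $e^{\omega/2}L^2$.

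\begin{lemma}\label{exppol}
Let $(\Delta-\la^2)p=0$ in $\rr^2$ and $\|(1+|z|)^{-m}e^{-\eta\cdot z}p\|\leq1$.

\noindent(i) If $t>0$, then $p=\sum_{j\leq m,\pm}c_j^\pm\pl_t^je_\sigma^\pm$ with unique coefficients $|c_j^\pm|\leq C$. For large $t$, the constant $C$ is independent of $\sigma$.

\noindent(ii) If $t=0$, then $p$ lies in the closed span of the $\pl_t^je^\pm_\sigma$ in $e^{\omega/2}L^2$.
\end{lemma}
\begin{proof}
(i) The conjugated symbol $|\xi|^2-\kappa^2-2it\xi_1$ vanishes only at $(0,\pm\kappa)$. So $p=q_+e_\sigma^++q_-e_\sigma^-$ with polynomials $q_\pm$ of degree at most $m$, and each term is a solution. The top degree part of $q_\pm$ is killed by $t\pl_1\pm i\kappa\pl_2$. It is therefore a multiple of $(x_1\pm itx_2/\kappa)^j$, the top degree part of $(\pl_t^je^\pm_\sigma)/e_\sigma^\pm$. Induction on the degree gives the expansion. As $t\to\infty$, we have $e^{-tx_1}\pl_t^je_\sigma^\pm=e^{\pm i\kappa x_2}((x_1\pm ix_2)^j+o(1))$ on the unit disc. The Gram matrix of these functions on the disc thus has an invertible limit, which gives the uniform bound.

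(ii) Suppose that $f\in e^{-\omega/2}L^2$ annihilates all the $\pl_t^je_\sigma^\pm$. Then the restriction of $\hat f$ to the circle $|\xi|=\la$ vanishes to infinite order at $(0,\pm\la)$. As a function of the angle it is of class $\mc Q$, again by Cauchy's inequality, so it is zero. Dividing $\hat f$ by $|\xi|^2-\la^2$, we get $f=(\Delta-\la^2)v$ with $v$ rapidly decreasing. Hence $\cjg f,p\cjd=0$.
\end{proof}

\subsection{Construction on the surface}

\begin{prop}\label{families}
(i) Fix $\theta$. Every $t_0\geq0$ lies in a relatively open interval $I\subset[0,\infty)$ with the following property. If $t_1\in I$, $t_1>0$ and $u\in\mc H(t_1\theta)$, there is a family $(u_t)_{t\in I}$ with $u_{t_1}=u$ such that $e^{-t\theta\cdot X}u_t$ is of class $\mc Q$ in $e^{\omega/2}L^2$, and $\pl_t^nu_t\in\mc H(t\theta)$ for all $n\geq0$.

\noindent(ii) There are $m,A,C$ and right inverses $\mc R_\sigma$ of $P$, $\sigma\in\Sigma$, with the following property. For $f\in L^2_c$, the map $\sigma\mapsto e^{-\eta\cdot X}\mc R_\sigma f\in\rho^mL^2$ is $C^2$, and
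\begin{equation}\label{Rbound}
\|\mc R_\sigma f\|_{-m,\eta}+\|\pl_\sigma\mc R_\sigma f\|_{-m,\eta}\leq C(1+t)^A\|f\|_{7,\eta}.
\end{equation}
\end{prop}
\begin{proof}
We take $Y=e^{-\omega/2}L^2$ for (i) and $Y=\rho^{-6}L^2$ for (ii).

\emph{Step 1: deforming one function.} Fix $L>r_0+4$. Let $\chi_i$ and $\til\chi_i$ be cutoffs in $E_i$ which pass from $0$ to $1$ on $\{L\leq\rho\leq L+1\}$ and $\{L-3\leq\rho\leq L-2\}$ respectively. Take $v\in H^2_c(M)$, functions $f_i\in Y$ supported in $E_i\cap\{\rho\geq L\}$, and finitely many constants $c_{ij}^\pm$. Define
\begin{equation}\label{elem}
U_\sigma=v+\sum_i\til\chi_iU_{i,\sigma},\qquad U_{i,\sigma}=e^{\eta\cdot z}(k_\sigma*f_i)+\sum_{j,\pm}c_{ij}^\pm\pl_t^je_\sigma^\pm .
\end{equation}
Then
\begin{equation}\label{Pelem}
e^{-\eta\cdot X}PU_\sigma=e^{-\eta\cdot X}Pv+\sum_ie^{-\eta\cdot(X-z)}\Big(f_i+e^{-\eta\cdot z}\big([\Delta,\til\chi_i]+\til\chi_iV\big)U_{i,\sigma}\Big).
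\end{equation}
Here $X-z$ is bounded and $V$ maps $e^{\omega/2}L^2$ to $Y$. Near the support of $d\til\chi_i$, the function $U_{i,\sigma}$ and its $\sigma$-derivatives solve the free equation, so \eqref{cacc} controls the commutator.

In case (i), \eqref{kQ} and Lemma \ref{Q} show that $e^{-\eta\cdot X}U_\sigma\in e^{\omega/2}L^2$ and $e^{-\eta\cdot X}PU_\sigma\in Y$ are of class $\mc Q$ in $t$. By \eqref{kpoly}, each $t$-derivative of the former lies in some $\rho^mL^2$. In case (ii), \eqref{kpoly} with $|\alpha|\leq3$ shows that they are $C^2$ in $\sigma$, with values in some $\rho^mL^2$ and in $Y$. These statements hold in operator norm with respect to the data $(v,f_i,c_{ij}^\pm)$.

Now fix $\sigma_0=(t_0,\theta_0)$ and $\eta_0=t_0\theta_0$. If $\|u\|_{-m,\eta_0}<\infty$ and $e^{-\eta_0\cdot X}Pu\in Y$, put
\begin{equation}\label{data}
v=\Big(1-\sum_i\chi_i\Big)u,\quad f_i=e^{-\eta_0\cdot z}(\Delta-\la^2)(\chi_iu),\quad p_i=\chi_iu-e^{\eta_0\cdot z}(k_{\sigma_0}*f_i).
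\end{equation}
Then $f_i\in Y$, and $p_i$ is a free solution in $\rr^2$. If $t_0>0$, Lemma \ref{exppol}(i) expands $p_i$ with coefficients $c_{ij}^\pm$, and the family \eqref{elem} satisfies $U_{\sigma_0}=u$.

\emph{Step 2: right inverses near $\sigma_0$.} For $f\in Y$, apply Step 1 to $u=R(e^{\eta_0\cdot X}f)$, with $R$ from Proposition \ref{solve}. Call the resulting family $\mc E_\sigma f$, and put $\mc N_\sigma=e^{-\eta\cdot X}P\mc E_\sigma:Y\to Y$. If $t_0>0$, then $\mc N_{\sigma_0}=1$.

If $t_0=0$, the map $f\mapsto p_i$ is bounded into a polynomially weighted space of free solutions. It is therefore compact into $e^{\omega/2}L^2$. We define $c_{ij}^\pm$ by projecting $p_i$ orthogonally, in the latter space, on the span of the $\pl_t^je_{\sigma_0}^\pm$ with $j\leq J$. By Lemma \ref{exppol}(ii) and compactness, the error tends to zero in operator norm as $J\to\infty$. By \eqref{Pelem}, $\|\mc N_{\sigma_0}-1\|\leq1/2$ for large $J$.

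In both cases, for $\sigma$ near $\sigma_0$,
\[
\mc R^{\sigma_0}_\sigma=\mc E_\sigma\mc N_\sigma^{-1}e^{-\eta\cdot X}
\]
is a right inverse of $P$ on $e^{\eta\cdot X}Y$. To prove (i), take an interval $I$ on which it is defined. Let $U_\sigma$ be a family \eqref{elem} equal to $u$ at $(t_1,\theta)$, and set $u_t=U_\sigma-\mc R_\sigma^{\sigma_0}PU_\sigma$. Step 1 and Lemma \ref{Q} give the required properties.

\emph{Step 3: polynomial bounds.} In case (ii), let $t_0$ be large and take $L=t_0$. Assume $|\eta-\eta_0|\leq1/t_0$. On the support of $v$, the weights $e^{\eta\cdot X}$ and $e^{\eta_0\cdot X}$ are comparable. On the support of $\til\chi_i$, the function $e^{\eta\cdot(X-z)}$ is comparable to the constant $e^{\eta_0\cdot a_i}$, by \eqref{X}. The uniform bounds of Proposition \ref{solve} and Lemma \ref{exppol}(i), with \eqref{cacc} and \eqref{kpoly}, give
\[
\|v\|_{0,\eta}+\|Pv\|_{6,\eta}+e^{-\eta_0\cdot a_i}\big(\|f_i\|_Y+|c_{ij}^\pm|\big)\leq Ct_0^A\|f\|_Y .
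\]
The range of $j$ and the constants $C,A$ are independent of $\sigma_0$. The factors $e^{\pm\eta_0\cdot a_i}$ cancel in $e^{-\eta\cdot X}\mc E_\sigma$ and in $\mc N_\sigma$. So these operators and their first two derivatives are $O(t_0^{A'})$, as maps from $Y$ to a fixed space $\rho^mL^2$ and to $Y$ respectively. It follows that $\|\mc N_\sigma^{-1}\|\leq2$ on a disc $|\eta-\eta_0|\leq ct_0^{-A'}$, and that $\mc R_\sigma^{\sigma_0}$ satisfies \eqref{Rbound} there.

These discs, with finitely many neighbourhoods from Step 2, cover $\Sigma$. Choose a subordinate locally finite partition of unity with bounded overlap and polynomially bounded first derivatives. The corresponding convex combination of the local right inverses is the family $\mc R_\sigma$.
\end{proof}

\section{Scattering and the Wronskian at infinity}\label{sec5}

\begin{lemma}\label{rellich}
(i) If $v\in L^2$ and $Pv$ is rapidly decreasing, then $v$ is rapidly decreasing. If in addition $Pv=0$ on $\{\rho>r_1\}$, where $r_1\geq r_0$, then $v=0$ there.

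\noindent(ii) If a rapidly decreasing function $f$ annihilates all scattering solutions, then $R_Vf$ is rapidly decreasing and $f$ annihilates $\mc H(0)$.
\end{lemma}
\begin{proof}
(i) In each end, the Fourier transform of $(\Delta-\la^2)(\chi_iv)$ belongs to every Sobolev space. It vanishes on $|\xi|=\la$ because $v\in L^2$. Its quotient by $|\xi|^2-\la^2$ therefore belongs to every Sobolev space as well. The second assertion follows from unique continuation and the theorem that a rapidly decreasing solution of $(\Delta+V-\la^2)v=0$ near infinity, with $V=O(1/|z|)$, vanishes near infinity \cite[Section 14.7]{Ho}.

(ii) We have $R_Vf-\rho^{-1/2}e^{-i\la\rho}v_\infty\in L^2$ for a smooth function $v_\infty$ on the circles at infinity. By Green's formula, pairing $f$ with the scattering solution of datum $f_+$ gives a nonzero multiple of $\int v_\infty f_+$. So $v_\infty=0$ and (i) applies. An integration by parts finishes the proof.
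\end{proof}

From now on we assume the hypotheses of Theorem \ref{main}. Objects attached to $(M_j,g_j,V_j)$ carry the index $j$, and the ends are identified by their coordinates. Note that $X_1-X_2$ is bounded there. Suppose that $P_ju_j\in L_c^2(M_j)$, and that $\|u_1\|_{-m,\eta}$ and $\|u_2\|_{-m,-\eta}$ are finite for some $m$. Define
\[
\W(u_1,u_2)=\cjg P_2(\chi u_1),u_2\cjd-\cjg\chi u_1,P_2u_2\cjd ,
\]
where $\chi$ is supported in the ends and equals $1$ near infinity. By Green's formula, this is independent of $\chi$. If $\chi$ vanishes on the supports of the $P_ju_j$, then
\begin{equation}\label{Wint}
\W(u_1,u_2)=\big\cjg[\Delta,\chi]u_1+\chi(V_2-V_1)u_1,u_2\big\cjd=-\cjg u_1,P_1(\chi u_2)\cjd .
\end{equation}

\begin{prop}\label{ortho}
For every $\eta\in\rr^2$, the form $\W$ vanishes on $\mc H_1(\eta)\times\mc H_2(-\eta)$.
\end{prop}
\begin{proof}
Let first $\eta=0$ and $u_2\in\mc H_2(0)$. Let $u_1$ and $\til u$ be scattering solutions of $P_1$ and $P_2$ with the same datum. Since the scattering matrices agree, $w=\chi u_1-\til u$ is in $L^2(M_2)$. It is rapidly decreasing by Lemma \ref{rellich}(i), so $\W(u_1,u_2)=\cjg P_2w,u_2\cjd=0$. Lemma \ref{rellich}(ii), applied to $P_1(\chi u_2)$, extends this to all $u_1\in\mc H_1(0)$.

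Now fix $\theta$. Let $I$ be an interval on which Proposition \ref{families}(i) holds both for $(P_1,\theta)$ and for $(P_2,-\theta)$. Suppose that the assertion is true at $t_*\theta$ for some $t_*\in I$. Let $t_1\in I$ be positive, and extend given elements of $\mc H_1(t_1\theta)$ and $\mc H_2(-t_1\theta)$ to families $u_{1,t}$ and $u_{2,t}$. By \eqref{Wint}, the function $\W(u_{1,t},u_{2,t})$ is of class $\mc Q$. Its derivatives at $t_*$ are sums of terms $\W(\pl_t^au_{1,t},\pl_t^bu_{2,t})|_{t=t_*}$, all of which vanish. By Lemma \ref{Q} it vanishes at $t_1$. The set of $t$ for which the assertion holds is thus open and closed in $[0,\infty)$, and it contains $0$.
\end{proof}

For $f_j\in L^2_c(M_j)$, put
\[
u_1^\sigma=\mc R_{1,(t,\theta)}f_1,\qquad u_2^\sigma=\mc R_{2,(t,-\theta)}f_2 .
\]
Since $P_ju_j^\sigma$ does not depend on $\sigma$, we have $\pl_\sigma u_1^\sigma\in\mc H_1(\eta)$ and $\pl_\sigma u_2^\sigma\in\mc H_2(-\eta)$. Define
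\[
H_\sigma(f_1,f_2)=\W\big(u_1^{(0,\theta)}-R_{V_1}f_1,u_2^{(0,\theta)}\big)+\int_0^t\W\big(\pl_su_1^{(s,\theta)},u_2^{(s,\theta)}\big)\,ds .
\]

\begin{coro}\label{primitive}
For both $\pl_\sigma=\pl_t$ and $\pl_\sigma=\pl_\vartheta$, and for $\phi_j\in H^2_c(M_j)$,
\begin{gather*}
\pl_\sigma H_\sigma(f_1,f_2)=\W(\pl_\sigma u_1^\sigma,u_2^\sigma),\\
H_\sigma(f_1,P_2\phi_2)=0,\qquad H_\sigma(P_1\phi_1,f_2)=\W(\mc R_{1,\sigma}P_1\phi_1-\phi_1,u_2^\sigma).
\end{gather*}
\end{coro}
\begin{proof}
If $h_\sigma\in\mc H_1(\eta)$ is any of the families above, Proposition \ref{ortho} gives $\W(h_\sigma,\pl_\sigma u_2^\sigma)=0$. Hence $\pl_\sigma\W(h_\sigma,u_2^\sigma)=\W(\pl_\sigma h_\sigma,u_2^\sigma)$. Using this in both variables, we get
\[
\pl_\vartheta H_\sigma=\W(\pl_\vartheta u_1,u_2)|_{t=0}+\int_0^t\pl_s\W(\pl_\vartheta u_1,u_2)\,ds ,
\]
which proves the first formula. If $f_2=P_2\phi_2$, then $u_2^\sigma$ agrees near infinity with an element of $\mc H_2(-\eta)$, which proves the second. The two sides of the third formula have the same $t$-derivative. They agree at $t=0$, because $R_{V_1}P_1\phi_1=\phi_1$.
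\end{proof}

\section{Identifying the potential and the surface}\label{sec6}

\subsection{Local operators between solutions}
The next two lemmas will be used twice, first in the ends and then in the compact part. Let $\Omega_j\subset M_j$ be open, and let $\Theta:\Omega_2\to\Omega_1$ be a diffeomorphism. A \emph{local operator of finite order} along $\Theta$ assigns to each solution of $P_1u=0$ on an open set $U\subset\Omega_1$ a solution $Bu$ of $P_2Bu=0$ on $\Theta^{-1}(U)$. It is required to be linear, to commute with restrictions, and to satisfy, for some integer $d$,
\begin{equation}\label{order}
|Bu(x)|\leq C\delta^{-d}\sup_{D(\Theta x,\delta)}|u|
\end{equation}
for small $\delta$, locally uniformly in $x$. Here $D(y,\delta)$ is the disc of centre $y$ and radius $\delta$.

\begin{lemma}\label{mixed}
Let $X_j:\Omega_j\to\rr^k$, $k\geq2$, be smooth embeddings with $X_2=X_1\circ\Theta$. For large $\eta\in\rr^k$, let $H_\eta$ be bilinear forms on $L^2_c(\Omega_1)\times L^2_c(\Omega_2)$. Assume that there is $A$ such that, on functions with supports in any fixed compact sets, each $H_\eta$ is bounded and
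\begin{align*}
|(H_\eta-H_{\eta'})(f_1,f_2)|&\leq C|\eta|^A\|e^{-\eta\cdot X_1}f_1\|\,\|e^{\eta\cdot X_2}f_2\|\qquad\text{if }|\eta-\eta'|\leq1,\\
|H_\eta(P_1\phi_1,f_2)|&\leq C|\eta|^A\big(\|e^{-\eta\cdot X_1}\phi_1\|+\|e^{-\eta\cdot X_1}P_1\phi_1\|\big)\|e^{\eta\cdot X_2}f_2\|,\\
H_\eta(f_1,P_2\phi_2)&=0,
\end{align*}
where $\phi_j\in H_c^2(\Omega_j)$. Then there is a bilinear form $F(f_1,f_2)$, defined when $\operatorname{supp}f_1$ and $\Theta(\operatorname{supp}f_2)$ are disjoint, which equals $\lim_{t\to\infty}H_{t\theta}(f_1,f_2)$ whenever the unit vector $\theta$ satisfies
\begin{equation}\label{sep}
\min_{\operatorname{supp}f_1}\theta\cdot X_1>\max_{\operatorname{supp}f_2}\theta\cdot X_2 .
\end{equation}
Moreover, the formula
\[
\cjg Bu,f_2\cjd=F(P_1(\chi_0u),f_2),\qquad\chi_0\in C_c^\infty(U),\quad\chi_0=1\text{ near }\Theta(\operatorname{supp}f_2),
\]
defines a local operator of finite order along $\Theta$.
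\end{lemma}
\begin{proof}
Suppose that the gap in \eqref{sep} is at least $\delta\in(0,1)$. The unit increments of $H_{t\theta}$ are $O(t^Ae^{-\delta t})\|f_1\|\|f_2\|$. So the limit exists and is $O(\delta^{-A-1})\|f_1\|\|f_2\|$. If $\theta$ and $\theta'$ both satisfy \eqref{sep}, so does the shorter arc between them, with a uniform gap. Joining $t\theta$ to $t\theta'$ in $O(t)$ unit steps along this arc shows that the two limits agree.

If $X_1(\operatorname{supp}f_1)$ and $X_2(\operatorname{supp}f_2)$ are at distance at least $\delta$, split each $f_j$ into $O(\delta^{-2})$ pieces whose images have diameter at most $\delta/4$. Every pair of pieces satisfies \eqref{sep} with gap $\delta/2$ in some direction. Define $F$ as the sum of the limits. Passing to a common refinement shows that $F$ does not depend on the splitting, and
\[
|F(f_1,f_2)|\leq C\delta^{-A-5}\|f_1\|\|f_2\|.
\]
Splitting $\phi_j$ by a smooth partition of unity, we also get $F(P_1\phi_1,f_2)=0$ and $F(f_1,P_2\phi_2)=0$, whenever the pair $(\phi_1,f_2)$, respectively $(f_1,\phi_2)$, satisfies the disjointness condition. The first identity shows that $Bu$ is independent of $\chi_0$, and the second that $P_2Bu=0$. Finally, \eqref{order} follows from the bound on $F$ and interior elliptic estimates, on taking $\chi_0$ at scale $\delta$.
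\end{proof}

\begin{lemma}\label{rigid}
Let $\Omega\subset\cc$ be a domain and $q_1,q_2\in L^\infty(\cc)$. Let $B$ be a local operator of finite order along the identity of $\Omega$, from solutions of $\Delta+q_1$ to solutions of $\Delta+q_2$. Assume one of the following:

\noindent(a) $B$ is the identity on a nonempty open subset of $\Omega$;

\noindent(b) $\Omega=\{|z|>r_1\}$ and, for each $\delta\in(0,1]$ and each $\nu$,
\begin{equation}\label{decay}
|Bu(x)-u(x)|\leq C_{\delta,\nu}|x|^{-\nu}\sup_{D(x,4\delta)}|u|\qquad\text{for large }|x|.
\end{equation}
Then $B$ is the identity and $q_1=q_2$ on $\Omega$.
\end{lemma}
\begin{proof}
We use the solutions $Z_{j,x}$ and the coefficients $c_j(u,x)$ of Lemma \ref{bers}, for $q=q_1$. By \eqref{order}, $Bu(x)=0$ if $u=O(|z-x|^{d+1})$. Hence
\[
Bu(x)=\sum_{|j|\leq d}b_j(x)c_j(u,x),\qquad b_j(x)=(BZ_{j,x})(x),
\]
and the $b_j$ are locally bounded. The functions $b_j-\delta_{j0}$ vanish on an open set in case (a). They are $O(|x|^{-\infty})$ in case (b).

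Let $0\leq l\leq d$, and suppose that $b_j=0$ almost everywhere for $|j|>l$. On any bounded open set, for large $\tau>0$, the equation $(\Delta+q_1)u=0$ has solutions $u_\tau=e^{\tau z}(1+o(1))$, where the error tends to zero uniformly. This follows from \cite[Lemma 1.3]{Na}; see also \cite[Section 2]{Fe}. Lemma \ref{bers}, with $\delta=1/\tau$ and $p=e^z$, shows that $\tau^{-|j|}e^{-\tau x}c_j(u_\tau,x)$ tends locally uniformly to $1/j!$ for $j\geq0$, and to $0$ for $j<0$. Therefore
\[
v_\tau=\tau^{-l}e^{-\tau z}Bu_\tau\longrightarrow b_l/l!\qquad\text{in }L^\infty_{\rm loc}.
\]
The equation for $Bu_\tau$ reads $4\pl_{\bar z}v_\tau=\tau^{-1}(\Delta+q_2)v_\tau$. Passing to the limit in distributions, we see that $b_l$ agrees almost everywhere with a holomorphic function. The phase $\tau\bar z$ shows likewise that $b_{-l}$ is antiholomorphic. Under either hypothesis, it follows that $b_{\pm l}=\delta_{l0}$ almost everywhere.

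Descending induction on $l$ gives $Bu=u$. Applying this to the solutions $Z_{0,x}$, which do not vanish near $x$, we get $q_1=q_2$.
\end{proof}

\subsection{The ends}

\begin{prop}\label{atinfinity}
We have $V_1=V_2$ near infinity in every end.
\end{prop}
\begin{proof}
By relabelling it suffices to treat $E_1$. Subtracting constants from the harmonic maps, we may assume that $X_j=z+O(\rho^{-1})$ in $E_1$. On suitable neighbourhoods $\Omega_j$ of infinity in $E_1$, the maps $X_j$ are diffeomorphisms onto the same exterior disc. Set $\Theta=X_1^{-1}\circ X_2$, so that $\Theta x=x+O(|x|^{-1})$.

\emph{Step 1: an estimate for $\W$.} Let $m$ be the exponent in \eqref{Rbound} for $P_1$. Let $h\in\mc H_1(\eta)$ with $\|h\|_{-m,\eta}<\infty$, and let $f_2\in L^2_c(E_1)$. Fix a large $\nu$. For $t\geq t_\nu$, the dual form of Proposition \ref{global}, with $\varrho=\varrho_{\nu,m}$, provides a solution of $P_2u_2=f_2$ with
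\[
\|\varrho^{-1}e^{\eta\cdot X_2}u_2\|\leq C_\nu\|\rho^{2-\nu}e^{\eta\cdot X_2}f_2\|.
\]
By Proposition \ref{ortho}, $\W(h,u_2^\sigma)=\W(h,u_2)$. In the ends other than $E_1$, the function $(|h|+|dh|)u_2$ is integrable. Sending the cutoff in $\W$ to infinity there, we see that these ends contribute nothing. This matters because the constants $a_i$ of the two surfaces may differ.

In $E_1$, take a cutoff $\chi$ varying on $\{t\leq\rho\leq t+1\}$. Near its support $\eta\cdot(X_1-X_2)$ is uniformly bounded, so
\[
\|\rho^\nu e^{-\eta\cdot X_2}P_2(\chi h)\|\leq C_\nu t^{m+\nu+1}\|h\|_{-m,\eta}.
\]
We insert this in $\W(h,u_2)=\cjg P_2(\chi h),u_2\cjd-\cjg\chi h,f_2\cjd$. Estimating $\cjg\chi h,f_2\cjd$, respectively $\cjg(1-\chi)h,f_2\cjd$, by the Cauchy--Schwarz inequality, we obtain
\begin{align}
|\W(h,u_2^\sigma)|&\leq C_\nu t^{m+\nu+1}\|h\|_{-m,\eta}\|\rho^me^{\eta\cdot X_2}f_2\|,\label{W1}\\
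|\W(h,u_2^\sigma)+\cjg h,f_2\cjd|&\leq C_\nu t^{m+\nu+1}\|h\|_{-m,\eta}\sum_{j=1,2}\|\rho^{2-\nu}e^{\eta\cdot X_j}f_2\|.\label{W2}
\end{align}
By Corollary \ref{primitive}, \eqref{Rbound} and \eqref{W1} for one value of $\nu$, the forms $H_\sigma$ satisfy the hypotheses of Lemma \ref{mixed}. Let $F$ and $B$ be the resulting form and local operator.

\emph{Step 2: $B$ satisfies \eqref{decay}.} Put
\[
H'_\sigma(f_1,f_2)=H_\sigma(f_1,f_2)+\cjg u_1^\sigma-R_{V_1}f_1,f_2\cjd .
\]
By Corollary \ref{primitive}, both $\pl_\sigma H'_\sigma(f_1,f_2)$ and $H'_\sigma(P_1\phi,f_2)$ have the form estimated in \eqref{W2}. The corresponding functions $h$ are $\pl_\sigma u_1^\sigma$ and $\mc R_{1,\sigma}P_1\phi-\phi$.

Fix $\delta$ and let $|x|$ be large. Let $u$ be a solution in $D(x,4\delta)$ with $|u|\leq1$, and let $f_2$ be supported in $D(x,\delta)$ with $\|f_2\|=1$. Set $\phi=\chi_0u$, where $\chi_0\in C_c^\infty(D(x,4\delta))$ equals $1$ on $D(x,3\delta)$. Split $P_1\phi=\sum_{a=1}^4f^a$ according to the four quadrants centred at $x$, and let $\theta_a$ be their bisectors. Since $3/\sqrt2>2$, for large $|x|$ we have
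\[
\theta_a\cdot(X_1(y)-X_j(y'))\geq\delta,\qquad y\in\operatorname{supp}f^a,\quad y'\in D(x,\delta),\quad j=1,2 .
\]
Hence $H'_{(t,\theta_a)}(f^a,f_2)\to F(f^a,f_2)-\cjg R_{V_1}f^a,f_2\cjd$ as $t\to\infty$. Fix a point $\sigma_*$ on the circle $t=t_\nu$. Let $\Gamma_a$ run from $\sigma_*$ along this circle to $(t_\nu,\theta_a)$, and then radially to infinity. Summing over $a$ and using $R_{V_1}P_1\phi=\phi$, we get
\[
\cjg Bu-u,f_2\cjd=H'_{\sigma_*}(P_1\phi,f_2)+\sum_{a=1}^4\int_{\Gamma_a}d_\sigma H'_\sigma(f^a,f_2).
\]
Apply \eqref{W2} and \eqref{Rbound}. The product of the exponential weights is $O_\nu(1)$ on the circle and at most $e^{-\delta t}$ on the rays. Thus $\|Bu-u\|_{L^2(D(x,\delta))}\leq C_{\delta,\nu}|x|^{9-\nu}$ for every large $\nu$. Since $P_2(Bu-u)=(V_1-V_2)u$, interior estimates give \eqref{decay}.

\emph{Step 3: conclusion.} Let $d$ be as in \eqref{order}, and apply \eqref{decay} to the solution $Z=Z_{d+1,\Theta x}$ of Lemma \ref{bers}. We have $BZ(x)=0$, while $|Z(x)|\geq\frac12|x-\Theta x|^{d+1}$ for large $|x|$. So $\Theta x-x=O(|x|^{-\infty})$, and the same is then true of $X_2-X_1=X_1\circ\Theta-X_1$. This function is harmonic in $E_1$, hence zero. Thus $\Theta$ is the identity, and Lemma \ref{rigid}(b) applies.
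\end{proof}

\subsection{The compact part}
It remains to solve an inverse boundary problem. For smooth potentials this is done in \cite{CLT}. We give a proof for bounded potentials. The recovery of the complex structure follows the idea of \cite{CLT} of reading holomorphic functions from the growth of solutions, and then uses their algebra as in \cite{Bel}.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_1>r_0+1$ such that $V_1=V_2$ for $\rho>r_1$. Put
\[
\Omega_j=\{\rho<r_1+1\}\subset M_j,\qquad \mc C=\{r_1<\rho<r_1+1\},\qquad\mc S_j=\{u\in L^2(\Omega_j):P_ju=0\}.
\]
By Lemma \ref{rellich}(i), scattering solutions of $P_1$ and $P_2$ with the same datum agree on $\mc C$.

The scattering solutions are dense in $\mc S_j$. Indeed, if $f\in L^2(\Omega_j)$ annihilates them, then $R_{V_j}f$ vanishes outside $\Omega_j$ by Lemma \ref{rellich}. It therefore belongs to $H_0^2(\Omega_j)$, and $f$ annihilates $\mc S_j$. Also, Lemma \ref{compact} with $\varphi=0$ gives $\|u\|\leq C\|u\|_{L^2(\mc C)}$ on $\mc S_j$. We thus obtain an isomorphism
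\[
T:\mc S_1\to\mc S_2,\qquad Tu=u\ \text{ on }\mc C .
\]

\emph{The conformal structure.} Orient both surfaces so that $z$ is holomorphic in $E_1$. Let $\mc A_j$ be the algebra of holomorphic functions of polynomial growth on $M_j$. Take a nonconstant $\Phi\in\mc A_1$, and let $\varphi_1=\operatorname{Re}\Phi$. The zeros of $d\varphi_1$ are isolated. So, by Rellich's compactness theorem, the infimum of $\|v\|_{H^1}+\tau\||d\varphi_1|v\|$ over $v\in H_0^1(\Omega_1)$ with $\|v\|=1$ tends to infinity with $\tau$. Lemma \ref{compact} and duality then give solutions
\[
u_\tau=e^{\tau\Phi}(1+v_\tau)\in\mc S_1,\qquad\|v_\tau\|\to0\quad\text{as }\tau\to\infty .
\]

Let $\varphi_2$ be the harmonic function on $\Omega_2$ with the same boundary values as $\varphi_1$. Suppose that $\varphi_1-\varphi_2>2\eps>0$ on a disc $D\subset\mc C$. Choose $\chi\in C_c^\infty(\Omega_2)$ equal to $1$ on a neighbourhood of the complement of a boundary layer in which $|\varphi_1-\varphi_2|<\eps$. By Lemma \ref{compact} and Caccioppoli's inequality,
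\[
ce^{2\eps\tau}\leq\|e^{-\tau\varphi_2}\chi Tu_\tau\|\leq C\|e^{-\tau\varphi_2}[\Delta,\chi]u_\tau\|\leq C\tau e^{\eps\tau}.
\]
This is false for large $\tau$, so $\varphi_1\leq\varphi_2$ on $\mc C$.

We apply the same argument to $-\Phi$ and $\pm i\Phi$. It shows that the restriction of $\Phi$ to $\{\rho>r_1\}$ extends to a harmonic function on $M_2$. This extension is holomorphic on an open subset of $E_1$, hence everywhere. By symmetry, the identification of the ends induces an isomorphism of algebras $\mc A_1\simeq\mc A_2$.

Now $M_j$ is a closed Riemann surface minus a nonempty finite set. It is therefore a smooth affine curve, with coordinate ring $\mc A_j$. So the isomorphism is induced by a biholomorphism $\Psi:M_1\to M_2$. Since $\mc A_2$ separates points, $\Psi$ is the identity on $\{\rho>r_1\}$. Write $\Psi^*g_2=e^{2\beta}g_1$.

\emph{The potential.} Pull $P_2$ back by $\Psi$ and multiply it by $e^{2\beta}$. We may then assume that $\Omega_1=\Omega_2=\Omega$ and $P_j=\Delta_{g_1}+q_j$, where
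\[
q_1=V_1-\la^2,\qquad q_2=e^{2\beta}(V_2\circ\Psi-\la^2).
\]
The real and imaginary parts of generators of $\mc A_1$ give a harmonic embedding $\til X:M_1\to\rr^k$. By Lemma \ref{compact} and duality, $P_1$ has right inverses $\til R_\eta$ on $L^2(\Omega)$, for $\eta\in\rr^k$, which are uniformly bounded in the norms $\|e^{-\eta\cdot\til X}\,\cdot\,\|$. For $u\in\mc S_1$, the function $Tu-u$ has compact support in $\Omega$, and $P_2(Tu-u)=(q_1-q_2)u$. So Lemma \ref{compact} shows that $T$ is uniformly bounded in these norms too.

Consequently the forms
\[
H_\eta(f_1,f_2)=\big\cjg T(R_{V_1}f_1-\til R_\eta f_1),f_2\big\cjd
\]
satisfy the hypotheses of Lemma \ref{mixed}, with both embeddings equal to $\til X$. If $f_2$ is supported in $\mc C$, then $T$ may be omitted, and $F(f_1,f_2)=\cjg R_{V_1}f_1,f_2\cjd$. The resulting local operator is thus the identity on $\mc C$. Applying Lemma \ref{rigid}(a) along chains of conformal coordinate discs, we conclude that $q_1=q_2$ on the connected set $\Omega$.
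\end{proof}

\section{Appendix}

We first record a quantitative form of the classical local expansion of solutions \cite{Ber}. Write $z^{[j]}=z^j$ for $j\geq0$ and $z^{[j]}=\bar z^{|j|}$ for $j<0$.

\begin{lemma}\label{bers}
Let $q\in L^\infty(\cc)$ and $d\in\mathbb N$. There are $\delta_0,C>0$, depending only on $d$ and $\|q\|_\infty$, with the following properties. For $x\in\cc$ and $|j|\leq d+1$, the equation $(\Delta+q)u=0$ has a solution $Z_{j,x}$ in $D(x,\delta_0)$ with
\[
|Z_{j,x}(x+z)-z^{[j]}|\leq C|z|^{|j|+3/2}.
\]
Every solution $u$ near $x$ has a unique expansion $u=\sum_{|j|\leq d}c_j(u,x)Z_{j,x}+O(|z-x|^{d+1})$. If $u$ is a solution in $D(x,\delta)$, $\delta\leq\delta_0$, and $p=\sum p_jz^{[j]}$ is bounded and harmonic in the unit disc, then
\[
|\delta^{|j|}c_j(u,x)-p_j|\leq C\eps,\qquad \eps=\sup_{|z|<1}|u(x+\delta z)-p(z)|+\delta\sup|p| .
\]
\end{lemma}
\begin{proof}
If $|f|\leq|z|^l$ in the unit disc, the equation $\Delta v=f$ has a solution, linear in $f$, with $|v|\leq C_l|z|^{l+3/2}$. To get it, subtract from the kernel $-\frac1{2\pi}\log|z-y|$ its Taylor polynomial of degree $l+1$ at $z=0$. Splitting the integral at $|y|=2|z|$ gives the bound $C_l|z|^{l+2}(1+|\log|z||)$. After rescaling $D(x,\delta_0)$ to the unit disc, a Neumann series in $|z|^{|j|}L^\infty$ then produces $Z_{j,x}$.

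Put $\til Z_j(z)=\delta^{-|j|}Z_{j,x}(x+\delta z)=z^{[j]}+O(\delta|z|^{|j|+1})$. We construct numbers $\til c_j=p_j+O(\eps)$, by induction on $l$, so that
\[
w_l=\Big(u(x+\delta z)-\sum_{|j|<l}\til c_j\til Z_j\Big)-\Big(p-\sum_{|j|<l}p_jz^{[j]}\Big)=O(\eps|z|^l).
\]
This holds for $l=0$. If it holds for $l\leq d$, the rescaled equation gives $\Delta w_l=O(\eps|z|^l)$. Hence $w_l$ is a harmonic function plus $O(\eps|z|^{l+3/2})$. It follows that $w_l=\sum_{|j|=l}\alpha_jz^{[j]}+O(\eps|z|^{l+1})$ with $\alpha_j=O(\eps)$. Setting $\til c_j=p_j+\alpha_j$ for $|j|=l$ completes the step. Finally $c_j=\delta^{-|j|}\til c_j$, and uniqueness follows by comparing leading terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Ingham's theorem \cite{In} states the following. If $\eps(r)$ decreases to zero and $\int_1^\infty\eps(r)r^{-1}dr<\infty$, there is a function $b\neq0$ on $\rr$ with $\operatorname{supp}\hat b\subset[-1,1]$ and $b(s)=O(e^{-|s|\eps(|s|)})$. Apply it with $r\eps(r)=\omega(r)+\sqrt r$, and set
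\[
V(x_1,x_2)=c\,e^{i(2\la+2)x_1}b(x_1)b(x_2).
\]
By subadditivity $V=O(e^{-\omega(|z|)-\sqrt{|z|}})$, and $V$ is nonresonant for small $c>0$.

Let $L^2_+$ be the space of $L^2$ functions whose Fourier transform is supported in $\{\xi_1\geq\la+1\}$. Both $V$ and the multiplier $(|\xi|^2-\la^2)^{-1}$ act boundedly on $L_+^2$. If $u_0$ is a free scattering solution, then $Vu_0\in L^2_+$. So, for small $c$, the Born series $u-u_0=\sum_{n\geq1}(-R_0V)^nu_0$ converges in $L^2_+$. The scattering solution $u$ thus differs from $u_0$ by an $L^2$ function, and $S_V(\la)=S_0(\la)$.
\end{proof}

\end{document}
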